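\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\title[The determinant equation and thin norm forms]{The determinant equation over a number field\\ and primes represented by thin norm forms}
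\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11N32 primary, 11N36, 11R44 secondary}

\begin{document}

\begin{abstract}
We prove a bilinear estimate for the equation $\det(z,w)=b$, where $z,w$ are vectors over the integers of a number field and $b$ is a rational integer. We average the associated kernel over the space of lattices and count its large singular values by induction on the prime factors of $b$. As an application, we show that certain incomplete norm forms of degree $10$ in $6$ variables represent infinitely many primes. These forms have density $3/5$, compared with $2/3$ for Heath-Brown's $x^3+2y^3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A factorisation of $a^2-db^2$ amounts to a pair of vectors $z,w$ with $\det(z,w)=b$. To find primes of this shape with $b$ confined to a thin set, one must therefore count solutions of the determinant equation with an arbitrary weight on one of the two vectors. The extreme case $b=1$ contains Landau's problem on $n^2+1$. For a single determinant, Grimmelt and Merikoski \cite{GM,GMquad} obtain strong estimates from the automorphic kernel when one of the factors is summed smoothly. Such estimates give large prime factors but do not by themselves give primes.

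Say that a polynomial has \emph{density} $\vartheta$ if it takes $X^{\vartheta+o(1)}$ values up to $X$. Friedlander and Iwaniec \cite{FI} found primes in $a^2+b^4$, of density $3/4$, and Heath-Brown \cite{HB} in $x^3+2y^3$, of density $2/3$. Maynard \cite{Maynard} treated incomplete norm forms of higher degree and density at least $15/22$. Smaller densities have been reached by shortening the range of a variable, namely $43/67$ by Li \cite{Li} and $0.619$ by Harman and Lewis \cite{HL}. In this paper we reach $3/5$ for a homogeneous form. We let $a$ run over the integers of a number field and keep $b$ in $\Z$.

Our main estimate needs some notation. Throughout, $K$ is a number field of degree $k\geq3$ and class number one, $\OO$ is its ring of integers and $K_\infty=K\otimes\R$. We write $|\cdot|$ for the absolute norm of an element or ideal of $K$. On $K_\infty$ and $K_\infty^2$ we let $\|\cdot\|_v$ be the Euclidean length at the archimedean place $v$, and $\|\cdot\|=\max_v\|\cdot\|_v$. The ball
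\[
\B(N):=\{z\in K_\infty^2:\|z\|\leq N^{1/2k}\}
\]
has volume $\asymp N$. We say that $z$ has \emph{size} $N$ if $\|z\|_v\asymp N^{1/2k}$ for all $v$. A vector of $\OO^2$ is \emph{primitive} if its coordinates are coprime.

\begin{definition}[Factorable weight]\label{def:weight}
Let $X$ be large and let $\eta,\eta'>0$. Let $P_1,\dots,P_J\geq X^\eta$ be such that the intervals $(P_j,2P_j]$ are disjoint and $B:=P_1\cdots P_J\leq X$. A \emph{product weight} is a Dirichlet convolution $\nu=\nu_1*\cdots*\nu_J$, where $\nu_j$ is supported on the rational primes in $(P_j,2P_j]$ and
\[
0\leq\nu_j\leq(\log X)^2/P_j,\qquad \sum_\ell\nu_j(\ell)\leq1 .
\]
We set $\nu=0$ on $\OO\setminus\Z_{>0}$. We call $\nu$ \emph{factorable} if in addition $X=B^{2k}$, $P_j\leq X^{2\eta}$ for $j<J$, and $X^{\eta'}\leq P_J\leq X^{2\eta'}$.
\end{definition}

\begin{definition}[Uniform function]
Let $F$ be supported on primitive vectors of $\OO^2$ of size $N$. We call $F$ \emph{$R$-uniform} if
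\[
\Bigl|\sum_{z\equiv z_0\ (\fq)}F(z)e(\xi\cdot z)\Bigr|\leq\frac NR
\]
for all ideals with $|\fq|\leq R$, all $z_0\in\OO^2$ and all frequencies $\|\xi\|\leq RN^{-1/2k}$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\eps>0$ and $C\geq1$. Let $\eta'>0$ be sufficiently small in terms of $K$ and $\eps$, and let $\eta>0$ be sufficiently small in terms of $\eta'$. Then there is $\delta>0$ such that the following holds. Let $\nu$ be factorable and
\[
X^{\frac12-\frac1{4k-4}+\eps}\leq N\leq CX^{1/2},\qquad 1\leq R\leq X^\delta .
\]
If $F$ is $R$-uniform and $F\ll1$, then
\[
\sum_{\substack{w\in\OO^2\cap\B(CX/N)\\ w\ \mathrm{primitive}}}\Bigl|\sum_zF(z)\,\nu(\det(z,w))\Bigr|^2\ll NR^{-\delta}.
\]
\end{theorem}

Without cancellation the left-hand side has order $N$. Of the $\asymp B^k$ possible determinants, only $O(B)$ are used.

\subsection{Applications to norm forms}
Let $d\in\OO$ be a non-square and put
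\[
\mathcal N(a,b):=|a^2-db^2|,\qquad a\in\OO,\quad b\in\Z .
\]
Up to sign this is an incomplete norm form for $K(\sqrt d)/\Q$, of degree $2k$ in $k+1$ variables. Its density is $\frac12+\frac1{2k}$.

\begin{theorem}\label{thm:primes}
Let $K$ have class number one and degree $k\in\{3,4,5\}$. Then for all large $H$
\[
\#\{(a,b)\in\OO\times\Z:\ \|a\|\leq H,\ 1\leq b\leq H,\ \mathcal N(a,b)\ \text{prime}\}\gg\frac{H^{k+1}}{(\log H)^2}.
\]
In particular, $\mathcal N$ represents infinitely many primes.
\end{theorem}

In every degree we break the parity barrier.

\begin{theorem}\label{thm:parity}
Let $K$ have class number one and degree $k\geq3$, and let $r\geq2$. Then the same lower bound holds for the number of pairs for which $\mathcal N(a,b)$ is a product of exactly $r$ distinct primes.
\end{theorem}

\subsection{An example}
Let $\theta=2^{1/10}$. The field $\Q(\theta^2)$ has class number one and ring of integers $\Z[\theta^2]$. Theorem \ref{thm:primes} with $d=\theta^2$ shows that infinitely many primes are, up to sign, of the form
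\[
N_{\Q(\theta)/\Q}\bigl(x_0+x_1\theta+x_2\theta^2+x_4\theta^4+x_6\theta^6+x_8\theta^8\bigr),\qquad x_i\in\Z .
\]

\subsection{Sketch of the proof of Theorem \ref{thm:main}}
Write $N=B^k/E$ and $M=B^kE$. Let $A$ be the matrix $\nu(\det(z,w))$, with $z$ of size $N$ and $w$ of size $M$. The constant functions give $A$ a singular value of order $1$. We call $E$ the \emph{imbalance}. The usual approach is to open $A^*A$. Its diagonal is small if $E<B$, and its off-diagonal part can be handled in mean square if $N<B^2$. For $k\geq3$ these two conditions are incompatible.

We proceed by removing one prime $\ell$ of $b$ at a time. If $\ell\mid\det(z,w)$, then $z$ and $w$ lie in a common sublattice of index $\ell^k$. So $A$ is an average over $\ell$ of direct sums of about $\ell^k$ operators $A_0$ of the same kind, with one prime fewer. A direct sum multiplies the number of large singular values by $\ell^k$. The main point is that this factor disappears after multiplying by the second copy of $A$. The only effect on that copy is to change it into an operator $A_1$ of imbalance $E/\ell^k$ (Lemma \ref{le:dilation}). For Schatten norms this gives roughly
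\[
\|A\|_p\lesssim\|A_0\|_p^{1-2/p}\,\|A_1\|_p^{2/p}.
\]
We iterate with $p=4k-2$. On average $(\log B,\log E)$ moves along a line of slope
\[
\kappa:=\frac{2k}{p-2}=\frac k{2k-2},
\]
and for $E\leq B^\kappa$ we find that $A$ has only $X^{O(\sqrt\eta)}$ large singular values.

After this, a very small saving suffices, and it comes from the last prime of $b$. The sum over that prime acts on pairs $(z_1,z_2)$ as a multiplicative convolution modulo $\det(z_1,z_2)$. It suppresses all characters except those of small conductor, and these are handled by the uniformity of $F$.

\subsection{Further discussion}
The passage from $A^*A$ to a congruence modulo $\det(z_1,z_2)$ is due to Friedlander and Iwaniec \cite{FI}. Merikoski \cite{Msparse} expanded this congruence into characters, applied the large sieve, and subtracted a structured approximation from the coefficients. Sections \ref{sec:uniform} and \ref{sec:main} use these ideas. Lemma \ref{le:poisson} is a form of the Type I estimate of Fouvry and Iwaniec \cite{FouvryI}. Our use of kernels on the group, with spectral quantities bounded by counting, follows the point of view of \cite{GM}, although we need no automorphic forms. The sieve combines the methods of Harman \cite{Harman} and of Ford and Maynard \cite{FM}. The new ingredient is the induction in Section \ref{sec:induction}, together with its use in Section \ref{sec:uniform}.

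Conditional results for other thin polynomials include $a^2+b^6$ and $a^2+b^8$ in the presence of exceptional characters \cite{FIill,Mexc}, and $ax^2+by^3$ under a conjecture on Hecke eigenvalues \cite{Mx2y3}.

We do not obtain an asymptotic formula. The bound in Theorem \ref{thm:primes} is one logarithm below the expected order, because we use only $b$ without small prime factors. For $k\geq6$ the range in Theorem \ref{thm:main} is too short for our sieve.

\section{Background}

Implied constants may depend on $K,d,\eps,\eta,\eta'$ and $C$. Exponents written $O(\cdot)$ depend only on $K$ unless indicated. We keep $p=4k-2$ and $\kappa=k/(2k-2)$, and $\ell$ denotes a rational prime.

\subsection{Standard estimates}
An ideal $\fa$ contains $O(N/|\fa|)$ non-zero $x$ with $\|x\|\ll N^{1/k}$. A non-zero $x\in\OO$ with $\|x\|\leq X^{O(1)}$ has $X^{o(1)}$ divisors $y$ with $\|y\|\leq X^{O(1)}$. We use the additive large sieve in $K_\infty$ and the multiplicative large sieve \cite{Huxley}
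\begin{equation}\label{eq:LS}
\sum_{|\fq|\leq Q}\ \sideset{}{^*}\sum_{\psi\ (\fq)}\Bigl|\sum_{\|n\|\ll N^{1/k}}c_n\psi(n)\Bigr|^2\ll(Q^2+N)\sum_n|c_n|^2 ,
\end{equation}
where $\psi$ runs over the primitive characters of $(\OO/\fq)^\times$.

We also use the Siegel--Walfisz theorem for a fixed number field \cite{Mitsui}. Let $\Xi$ be a Hecke character whose conductor and archimedean frequencies are at most $(\log x)^A$. Then $\sum_{|\fp|\leq x}\Xi(\fp)$ equals $\int_2^xy^{it}\,dy/\log y$ if $\Xi=|\cdot|^{it}$, and $0$ otherwise, up to $O_A(x(\log x)^{-A})$.

Let $\Omega$ be the set of primitive vectors in $\widehat\OO^2$, with its invariant probability measure. Let $\phi$ be periodic modulo $\fq$ and let $f$ be smooth and supported in $\B(CN)$. We say that $\phi f$ has \emph{complexity} $Q$ if $|\fq|\leq Q$, $\sup|\phi|\leq Q$, and the derivatives of order $j$ of $f$, rescaled to unit size, are $O_j(Q^{j+1})$. M\"obius inversion and Poisson summation give $c=c(K)>0$ such that
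\begin{equation}\label{eq:equid}
\sum_{z\in\OO^2\ \mathrm{primitive}}\phi(z)f(z)=\int_\Omega\phi\int_{K_\infty^2}f+O(Q^{O(1)}N^{1-c}).
\end{equation}
This fixes our normalisation of the measure on $K_\infty^2$. On $K_\infty$ we give $\OO$ covolume one.

\subsection{Operators on lattices}
Let $G=\SL_2(K_\infty)$ and $\Gamma=\SL_2(\OO)$. A \emph{lattice} is a module $L=g\OO^2$ with $g\in G$, and $dL$ is the finite invariant measure on $G/\Gamma$. Let $L_*$ be the set of primitive vectors of $L$. An \emph{operator} is a measurable family $Y=(Y_L)$ of matrices indexed by $L_*\times L_*$. We put
\[
\tr Y:=\int\sum_{z\in L_*}Y_L(z,z)\,dL,\qquad \|Y\|_2^2:=\tr Y^*Y,
\]
\[
n(Y,\tau):=\int\#\{\text{singular values of $Y_L$ greater than $\tau$}\}\,dL .
\]
By Siegel's formula the restriction to $\B(N)$ has trace $O(N)$. Let $\mu_s(Y):=\inf\{\tau:n(Y,\tau)\leq s\}$. For projections we have $\tr\Pi_1\Pi_2\leq\min\{\tr\Pi_1,\tr\Pi_2\}$. Writing $Y_iY_i^*$ as an integral of spectral projections therefore gives
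\begin{equation}\label{eq:rearr}
\|Y_1^*Y_2\|_2^2\leq\int_0^\infty\mu_s(Y_1)^2\mu_s(Y_2)^2\,ds .
\end{equation}

\subsection{Coordinates}
Let $z_1,z_2\in L_*$ with $\Delta=\det(z_1,z_2)\neq0$. There is a unique $u\in(\OO/\Delta)^\times$ with $z_2\equiv uz_1\bmod\Delta L$. We call $(\Delta,u)$ the \emph{type} of the pair, and we let $g\in G$ have columns $z_1$ and $z_2/\Delta$. The lattice $L$ has basis $z_1,(z_2-uz_1)/\Delta$, so $(\Delta,u,g)$ are coordinates for $(L,z_1,z_2)$. The group $\Gamma$ acts simply transitively on the pairs in $\OO^2$ of a given type. Unfolding gives
\begin{equation}\label{eq:unfold}
\int\sum_{\substack{z_1,z_2\in L_*\\ \det(z_1,z_2)\neq0}}f(L,z_1,z_2)\,dL=\sum_{\Delta\neq0}\ \sum_{u\in(\OO/\Delta)^\times}\int_Gf(\Delta,u,g)\,dg .
\end{equation}

\subsection{Raising and dilation}
Each $z\in L_*$ lies in exactly one submodule $L'\subset L$ with $L/L'\cong\OO/\ell$, namely $L'=\OO z+\ell L$. There are $O(\ell^k)$ such submodules, and each $L'/\sqrt\ell$ is a lattice. This embeds the square-summable functions on $L_*$ isometrically into the direct sum of the corresponding spaces for the $L'/\sqrt\ell$. We define $Y^{(\ell)}_L$ as the compression of $\bigoplus_{L'}Y_{L'/\sqrt\ell}$ to the image. Explicitly,
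\[
Y_L^{(\ell)}(w,z)=Y_{L'/\sqrt\ell}\bigl(w/\sqrt\ell,z/\sqrt\ell\bigr)
\]
if $z$ and $w$ lie in the same $L'$, and the entry is $0$ otherwise. This operation does not increase $\sup_L\|Y_L\|$. Hecke correspondences preserve $dL$, so
\begin{equation}\label{eq:raise}
n(Y^{(\ell)},\tau)\ll\ell^kn(Y,\tau),\qquad\tr Y^{(\ell)}\ll\ell^k\tr Y\quad\text{for }Y\geq0.
\end{equation}

For a weight $\nu$ on $\Z_{>0}$ let $A_\nu(w,z):=\nu(\det(z,w))$. Two primitive vectors lie in the same $L'$ exactly when $\ell$ divides their determinant. Hence for $\lambda$ supported on primes
\begin{equation}\label{eq:conv}
A_{\nu*\lambda}=\sum_\ell\lambda(\ell)A_\nu^{(\ell)} .
\end{equation}

\begin{lemma}\label{le:dilation}
Let $\nu$ be supported on integers prime to $\ell$, and let $Y$ be supported on a bounded set of vectors. Put $\mathrm a_\ell=\operatorname{diag}(\ell^{-1/2},\ell^{1/2})$. The kernel $(Y^{(\ell)*}A_\nu)(z_1,z_2)$ vanishes unless $(\Delta,\ell)=1$, and in that case
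\[
(Y^{(\ell)*}A_\nu)(\Delta,u,g)=(Y^*A_\nu)(\Delta,\ell u,g\mathrm a_\ell).
\]
\end{lemma}

\begin{proof}
The left-hand side is a sum over $w\in L_*\cap L'$, where $L'=\OO z_1+\ell L$. Modulo $\ell$ such a $w$ is a unit multiple of $z_1$, so $\det(z_2,w)$ is a unit multiple of $\Delta$. This proves the first claim.

Now let $(\Delta,\ell)=1$. At the primes dividing $\ell$ the module $L'$ has basis $z_1,\ell z_2$, and at all other primes it agrees with $L$. Thus $\ell z_2$ is primitive in $L'$. If $w$ is primitive in $L'$ but not in $L$, then $\det(z_2,w)$ is not prime to $\ell$. We may therefore extend the sum to all primitive $w\in L'$. Since $\det(z_2,w)=\det(\sqrt\ell z_2,w/\sqrt\ell)$, the sum is the value of $Y^*A_\nu$ at $(L'/\sqrt\ell,z_1/\sqrt\ell,\sqrt\ell z_2)$. This point has coordinates $(\Delta,\ell u,g\mathrm a_\ell)$.
\end{proof}

By \eqref{eq:unfold} this change of coordinates preserves the measure. A weight $V(w)$ placed between the two factors may be absorbed into $Y$, and it becomes $V_\ell(w):=V(\sqrt\ell w)$.

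\section{The number of large singular values}\label{sec:induction}

Let $\nu$ be a product weight and $E>0$. In this section we write $N=CB^k/E$ and $M=CB^kE$. Let $A(\nu,E)$ be the restriction of $A_\nu$ to $z\in\B(N)$ and $w\in\B(M)$. On its support $z$ has size $N$ and $w$ has size $M$, because the determinant is $\asymp B$ at every place. The operators $A(\nu,E)$ and $A(\nu,1/E)$ have the same singular values. For $E\geq1$ define
\[
\tau_0:=(X^\eta E/B)^{1/2},\qquad S(\nu,E)=S(\nu,1/E):=\sup_{\tau\geq\tau_0}\tau^p\,n(A(\nu,E),\tau).
\]

\begin{proposition}\label{prop:few}
We have $S(\nu,E)\ll X^{O(\sqrt\eta)}$ in each of the following cases.
\begin{enumerate}
\item $\nu$ is a product weight with all $P_j\leq X^{2\eta}$, and $1\leq E\leq B^\kappa$.
\item $\nu$ is factorable, with $\eta,\eta'$ as in Theorem \ref{thm:main}, and $1\leq E\leq B^\kappa X^{-\eps}$.
\end{enumerate}
\end{proposition}

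We begin with what direct counting gives.

\begin{lemma}\label{le:count}
Let $E\geq1$ and $A=A(\nu,E)$. For every $L$ we have $\|A_L\|^2\ll E$, and the diagonal entries of $A^*A$ are at most $X^{o(1)}E/B$. The off-diagonal part $W$ of $A^*A$ vanishes if $N<1$, and in general
\[
\|W\|_2^2\ll X^{o(1)}\bigl(NB^{-2}+N^{1-3/k}\bigr).
\]
\end{lemma}

\begin{proof}
Given $b$ and $z$ there are $O(E)$ vectors $w$ with $\det(z,w)=b$. Given $b$ and $w$ there are $O(1)$ vectors $z$. The first two claims follow from Schur's test and $\nu\leq X^{o(1)}/B$.

Let $b_i=\det(z_i,w)$ be in the support of $\nu$. If $\Delta=0$, then $z_2=(b_2/b_1)z_1$ with $b_2/b_1$ a positive rational unit, so $z_1=z_2$. Hence $W$ is supported on $\Delta\neq0$, $\|\Delta\|\leq N^{1/k}$. There
\[
w=(b_1z_2-b_2z_1)/\Delta,\qquad b_2\equiv ub_1\bmod\Delta .
\]
Write $z_2/\Delta=z_1'+sz_1$ with $z_1'$ orthogonal to $z_1$ at every place, so that $dg\asymp dz_1\,ds$. Given $\Delta,b_1,b_2,z_1$, the condition $w\in\B(M)$ confines $s$ to a set of volume $O(1/N)$. Thus $g$ lies in a set of volume $O(1)$.

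Expand $\|W\|_2^2$ by \eqref{eq:unfold}, with a second vector $w'$ and determinants $b_3,b_4$. We have $\Delta\det(w,w')=\pm(b_1b_4-b_2b_3)$. If this vanishes, then $w=w'$ as above, and the contribution is
\[
\ll\sum_{b_1,b_2}\nu(b_1)^2\nu(b_2)^2\sum_\Delta|(b_1,\Delta)|\ll X^{o(1)}NB^{-2}.
\]
Otherwise there are $X^{o(1)}$ choices of $\Delta$, and at most $|(b_1,b_3,\Delta)|$ choices of $u$. As $u$ is a unit, this ideal divides $b_0=\gcd(b_1,b_2,b_3,b_4)$. Its norm is therefore at most $\min\{b_0^k,N\}$. The quadruples with $b_0\asymp B_0$ have total weight at most $X^{o(1)}B_0^{-3}$, and $B_0^{-3}\min\{B_0^k,N\}\leq N^{1-3/k}$.
\end{proof}

In particular $S(\nu,E)\ll X^{O(1)}$, and $S(\nu,E)=0$ if $N<1$ or $J=0$. The next lemma is the induction step.

\begin{lemma}\label{le:step}
Let $\nu=\nu_0*\lambda$ be a product weight whose last factor $\lambda$ is supported in $(P,2P]$. Let $\nu^\ell$ be obtained from $\nu$ by replacing $\lambda(\ell)$ with $0$. For $E\geq1$ put
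\[
S_0=S(\nu_0,E),\qquad S_1=\max_{P<\ell\leq2P}S(\nu^\ell,E/\ell^k),\qquad U=(E^{1/\kappa}/B)^{k-1}.
\]
Then
\[
S(\nu,E)\ll X^{o(1)}\bigl(S_0^{1-2/p}S_1^{2/p}+P^{1-k}S_0+P^{O(1)}U\bigr).
\]
\end{lemma}

\begin{proof}
We may assume $N\geq1$. Write $A=A(\nu,E)$, let $\tau\geq\tau_0$ and put $r=n(A,\tau)$.

Suppose first that $\tau\leq P^k\tau_0$. The diagonal of $A^*A$ is less than $\tau^2/2$, so $r\ll\tau^{-4}\|W\|_2^2$. We have $U=E^{2k-4+2/k}B^{1-k}$, and Lemma \ref{le:count} gives
\[
\tau^pr\ll P^{O(1)}(E/B)^{2k-3}\bigl(NB^{-2}+N^{1-3/k}\bigr)\ll P^{O(1)}U\bigl(E^{-2/k}+N^{-1/k}\bigr),
\]
which is sufficient.

Now let $\tau>P^k\tau_0$. Let $\Pi$ be the spectral projection of $A^*A$ onto $(\tau^2,\infty)$. Then $\tr\Pi=r$ and $\|A\Pi\|_2^2\geq r\tau^2$. Put $A_0=A(\nu_0,E)$, and let $Y$ be the part of its singular value decomposition with singular values greater than $\tau/4$. Let $A_\ell$ and $Y_\ell$ be the restrictions of $A_0^{(\ell)}$ and $Y^{(\ell)}$ to $z\in\B(N)$, $w\in\B(M)$. By \eqref{eq:conv} we have $A=\sum_\ell\lambda(\ell)A_\ell$, and
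\[
|\tr(\Pi(A_\ell-Y_\ell)^*A)|\leq\tfrac14\tau\sqrt r\,\|A\Pi\|_2\leq\tfrac14\|A\Pi\|_2^2 .
\]
Since $A=A(\nu^\ell,E)+\lambda(\ell)A_\ell$, it follows that
\begin{equation}\label{eq:split}
\tfrac34r\tau^2\leq\sqrt r\,\max_\ell\|Y_\ell^*A(\nu^\ell,E)\|_2+\sum_\ell\lambda(\ell)^2\,\|Y_\ell\Pi\|_2\|A_\ell\Pi\|_2 .
\end{equation}

Consider the second term. Put $\lambda_+=(\log X)^2/P$ and $\sigma^2=\tau^2/4\lambda_+$. Splitting the spectrum of $A_0^*A_0$ at $\sigma^2$ and using \eqref{eq:raise}, we get
\[
\|Y_\ell\Pi\|_2\|A_\ell\Pi\|_2\leq\tr\bigl(\Pi(A_0^*A_0)^{(\ell)}\bigr)\leq r\sigma^2+O(P^k\sigma^{2-p}S_0).
\]
As $k-p/2=1-k$, the second term of \eqref{eq:split} is at most $\frac14r\tau^2+X^{o(1)}P^{1-k}\tau^{2-p}S_0$.

For the first term, Lemma \ref{le:dilation} gives
\[
\|Y_\ell^*A(\nu^\ell,E)\|_2\leq\|Y^*A_1\|_2,\qquad A_1=A(\nu^\ell,E/\ell^k).
\]
We have $\mu_s(Y)\leq(S_0/s)^{1/p}$, and $\mu_s(Y)=0$ for $s>(4/\tau)^pS_0$. Also
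\[
\mu_s(A_1)\leq(S_1/s)^{1/p}+(2P)^{k/2}\tau_0 .
\]
Since $p>4$ and $\tau_0<P^{-k}\tau$, inequality \eqref{eq:rearr} yields
\[
\|Y^*A_1\|_2^2\ll\tau^{4-p}\bigl(S_0^{1-2/p}S_1^{2/p}+P^{-k}S_0\bigr).
\]
Inserting both estimates into \eqref{eq:split} gives the required bound for $\tau^pr$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:few}]
Choose a convex function $f$ with $f(t)=\max\{t,0\}$ for $|t|\geq\sqrt\eta$ and $f''\ll\eta^{-1/2}$. For $E=X^x$ and $B=X^y$ put
\[
\Phi(x,y):=f\bigl((k-1)(|x|/\kappa-y)\bigr).
\]
Then $U\leq X^{\Phi(x,y)}$ and $\Phi(x,y-h)\leq\Phi(x,y)+(k-1)h$. For $x\geq0$ and $0\leq h\leq2\eta$ we claim that
\begin{equation}\label{eq:potential}
\Bigl(1-\frac2p\Bigr)\Phi(x,y-h)+\frac2p\,\Phi(x-kh,y)\leq\Phi(x,y)+O\bigl(\eta^{3/2}+\eta\mathbf 1_{y\ll\sqrt\eta}\bigr).
\end{equation}
If $x\geq kh$, the linear terms in the Taylor expansion of $f$ cancel because $\kappa=2k/(p-2)$. If $x<kh$, the three values of $\Phi$ differ by $O(\eta)$, and they all vanish unless $y\ll\sqrt\eta$. This proves \eqref{eq:potential}.

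In case (1), let $S_j^*$ be the supremum of $1+S(\nu,E)X^{-\Phi(x,y)}$ over $E\geq1$ and over all product weights belonging to $P_1,\dots,P_j$. It is finite and $S_0^*=1$. Let $\epsilon_j$ be the error term in \eqref{eq:potential} for $X^y=P_1\cdots P_j$. Lemma \ref{le:step} gives
\[
S_j^*\ll X^{o(1)}\bigl(X^{\epsilon_j}(S_{j-1}^*)^{1-2/p}(S_j^*)^{2/p}+S_{j-1}^*+X^{O(\eta)}\bigr).
\]
Hence $S_j^*\ll X^{2\epsilon_j+o(1)}S_{j-1}^*+X^{O(\eta)}$. There are $O(1/\eta)$ steps, and $O(\eta^{-1/2})$ of them have $y\ll\sqrt\eta$. So $\sum_j\epsilon_j\ll\sqrt\eta$. Finally $\Phi\ll\sqrt\eta$ when $E\leq B^\kappa$, which proves (1).

In case (2) we may assume that $\eps$ is small. Let $S^*$ be the supremum of $S(\nu,E)$ over the weights and imbalances in question, and apply Lemma \ref{le:step} with $P=P_J$. Since $\eta'$ is small in terms of $\eps$, case (1) applies to $S_0$, we have $S_1\leq S^*$, and $P^{O(1)}U\leq1$. Thus $S^*\ll X^{O(\sqrt\eta)}$.
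\end{proof}

\section{Cancellation for uniform functions}\label{sec:uniform}

From now on $\nu=\nu_0*\lambda$ is factorable, with $\lambda=\nu_J$ and $P=P_J$. We take $N$ as in Theorem \ref{thm:main} and put $M=X/N$ and $E=\max\{1,X^{1/2}/N\}$. Note that $E\leq B^\kappa X^{-\eps}$. We use the scale of parameters
\[
T_0=X^{\sqrt\eta},\qquad T_{i+1}=T_i^{C_1},
\]
where $C_1$ is large in terms of $K$ and $\eta'$. We take $\eta$ so small that $T_{12}\leq P$.

Fix a smooth bump function $\omega\geq0$ on a small neighbourhood of $1\in G$ on which $g\mapsto g\OO^2$ is injective. Let $V\geq0$ be a fixed smooth bump function rescaled to $\B(M)$. We choose it so that
\[
V'(w):=\int_G\omega(g)^2V(gw)\,dg\gg1\quad\text{on }\B(CM).
\]

\begin{proposition}\label{prop:minor}
Let $F_1,F_2$ be supported on primitive vectors of size $N$. Suppose that $F_1\ll1$, that $\sum|F_2|^2\ll N$, and that $F_2$ is $T_9$-uniform. Then
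\[
\mathcal I:=\sum_{w\in\OO^2_*}V'(w)\,(A_\nu F_2)(w)\,\overline{(A_\nu F_1)(w)}\ll N/T_0 .
\]
\end{proposition}

The proof needs two lemmas. The first says that characters of $\OO$ usually oscillate on the support of $\lambda$.

\begin{lemma}\label{le:char}
Let $0\leq\lambda'\leq\lambda$ and $T_0\leq T\leq P^{1/2}$. For all but $O(N/T)$ non-zero $\Delta\in\OO$ with $\|\Delta\|\ll N^{1/k}$ the following holds. Every character $\chi$ of $(\OO/\Delta)^\times$ with $|\sum_\ell\lambda'(\ell)\chi(\ell)|\geq1/T$ has conductor of norm at most $T^{O(1/\eta')}$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the set of primitive Dirichlet characters $\xi$ of conductor at most $X$ with $|\sum\lambda'(\ell)\xi(\ell)|\geq1/2T$. Apply the classical large sieve to the $j$-th power of this sum, with $j=\lceil2/\eta'\rceil$. This gives $\#\mathcal E\ll X^{o(1)}T^{2j}$. Put $Q=T^{2j+4}$.

For any integer $q$, at most $X^{o(1)}N/q$ of our $\Delta$ have norm divisible by $q$. We may therefore discard those $\Delta$ for which $|\Delta|$ has square-full part greater than $Q$, or is divisible by a conductor greater than $Q$ of a member of $\mathcal E$.

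Let $\chi$ be as in the statement, for one of the remaining $\Delta$. Its restriction to $\Z$ is induced by a primitive $\xi$ whose conductor divides $|\Delta|$. Only $O(1)$ primes in the support of $\lambda$ divide $|\Delta|$, so $\xi\in\mathcal E$. Hence $\xi$ has conductor at most $Q$. If a rational prime $q$ divides $|\Delta|$ exactly once, then the $q$-part of $\OO/\Delta$ is $\Z/q\Z$, and there $\chi$ agrees with $\xi$. So the conductor of $\chi$ has norm at most $Q^2$.
\end{proof}

The second lemma treats the problem in which the determinant runs over all of $\OO$.

\begin{lemma}\label{le:dense}
There is $C_2=C_2(K)$ with the following property. Let $T_0\leq T\leq N^{1/C_2}$. Let $F_1,F_2$ be supported on primitive vectors of size $N$, with $\sum|F_i|^2\ll N$, and let $F_2$ be $T^{C_2}$-uniform. Then
\[
\sum_\Delta\Bigl|\sum_{\det(y,z)=\Delta}F_1(y)F_2(z)\Bigr|^2\ll N^3/T .
\]
\end{lemma}

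\begin{proof}
Given $\Delta$, each of $y,z$ determines the other up to $O(1)$ choices. So the inner sum is $N\overline{c(\Delta)}$ with $c\ll1$. The term $\Delta=0$ is negligible and we redefine $c(0)=0$. By Cauchy--Schwarz in $y$ it suffices to show that
\begin{equation}\label{eq:densegoal}
\sum_{z,z'}F_2(z)\overline{F_2(z')}\,\mathcal H(z,z')\ll N^3/T^2,
\end{equation}
where, for a smooth majorant $f$ of the support of $F_1$,
\[
\mathcal H(z,z')=\sum_{y\in\OO^2}f(y)\,c(\det(y,z))\,\overline{c(\det(y,z'))}\ll N .
\]
We may discard any part of the matrix $\mathcal H$ whose Hilbert--Schmidt norm is $O(N^2/T^2)$. Let $T<Q_1<Q_2<Q_3<Q_4$, each a sufficiently large fixed power of the preceding one.

Write $D=\det(z,z')$. The pairs with $\|D\|_v\ll N^{1/k}/Q_1$ for some $v$ number $O(N^2/Q_1)$, and we remove them with a smooth cut-off. Each remaining type $(D,t)$ belongs to at most $Q_1^{O(1)}$ pairs, since two such pairs differ by an element of $\Gamma$ with entries $O(Q_1)$.

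The map $y\mapsto(\Delta,\Delta')=(\det(y,z),\det(y,z'))$ is a bijection from $\OO^2$ onto the solutions of $\Delta'\equiv t\Delta\bmod D$. Its inverse is $y=(\Delta'z-\Delta z')/D$. We separate the variables in $f(y)$ by Fourier series, at a cost of $Q_1^{O(1)}$. Up to a smooth factor in $z,z'$, this replaces $\mathcal H$ by
\[
\sum_{\Delta'\equiv t\Delta\ (D)}c_1(\Delta)c_2(\Delta')=\sum_{\fe\mid D}\frac1{\varphi(D\fe^{-1})}\sum_{\psi\ (D\fe^{-1})}\psi(t)\,\mathcal C_1(\psi)\,\mathcal C_2(\overline\psi).
\]
Here $|c_i|\leq|c|$ and $\fe=(\Delta,D)$. Also $\mathcal C_i(\psi)=\sum_nc_i(e_0n)\psi(n)$, where $e_0$ is a generator of $\fe$ whose conjugates have comparable size.

The terms with $|\fe|>Q_2$ are trivially $O(Q_1^{O(1)}N/Q_2)$ in total, so we discard them. Fix $\fe$ with $|\fe|\leq Q_2$, and consider the $\psi$ whose conductor $\fq$ has norm greater than $Q_3$. Write $(D)=\fe\fq\fr$. We use orthogonality in $t$, and for each $\fr$ we apply \eqref{eq:LS} to $\mathcal C_i^2$. The square of the Hilbert--Schmidt norm of this part is then
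\[
\ll Q_2^{O(1)}N^{-1}\sum_{|\fr|\ll N/Q_3}N^4\ll Q_2^{O(1)}N^4/Q_3 ,
\]
so we discard it too.

For $|\fq|\leq Q_3$ we pass to the primitive character and remove the conditions $(n,D\fe^{-1})=1$ by M\"obius inversion. We also insert the identity $|\fa|/\varphi(\fa)=\sum_{\fr\mid\fa}\mu^2(\fr)/\varphi(\fr)$ for $\fa=D\fe^{-1}$. Truncating these divisor sums at norm $Q_4$ changes each entry by $O(Q_3^{O(1)}N/Q_4)$. What remains is a sum of $Q_4^{O(1)}$ terms. For fixed $z'$, each is $N$ times a function of $z$ of complexity $Q_4^{O(1)}$. By Fourier expansion and the uniformity of $F_2$, they contribute $O(Q_4^{O(1)}N^3T^{-C_2})$ to \eqref{eq:densegoal}. This suffices if $C_2$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minor}]
Define $\widetilde F_i$ on the lattice $g\OO^2$, for $g$ in the support of $\omega$, by $\widetilde F_i(gy)=\omega(g)F_i(y)$. Let it be zero on all other lattices. Let $Z(z_2,z_1)=\widetilde F_2(z_2)\overline{\widetilde F_1(z_1)}$. Enlarge the constant $C$ in Section \ref{sec:induction} so that the balls there contain all the supports that occur below. Put
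\[
A=A(\nu,E),\qquad A_0=A(\nu_0,E),\qquad A_1=A(\nu,E/P^k).
\]
Then
\[
\mathcal I=\tr(A^*VAZ)=\sum_\ell\lambda(\ell)\tr\bigl(A_0^{(\ell)*}VAZ\bigr).
\]

\emph{Step 1: restriction to the large singular values.}
Proposition \ref{prop:few} applies to $A$, $A_0$, $A_1$ and $A(\nu_0,E/P^k)$. For each of them and $\tau\geq1$, the lattices on which the operator norm exceeds $\tau$ have measure
\begin{equation}\label{eq:tail}
\ll T_0^{O(1)}\tau^{-p}.
\end{equation}
After raising by $\ell$ the same holds with an extra factor $P^k$, by \eqref{eq:raise}.

Let $Y$ be the part of $A_0$ with singular values greater than $1/T_1$. Proposition \ref{prop:few} gives $\|Y\|_2\ll T_1^p$. By \eqref{eq:tail} for $A$, replacing $A_0$ by $Y$ changes $\mathcal I$ by $O(T_0^{O(1)}N/T_1)$. Next we replace $\nu$ by $\nu^\ell$ in the factor $A$. By \eqref{eq:tail} for $A_0^{(\ell)}$ this costs
\[
\ll T_0^{O(1)}P^{-1+2k/p}N\ll T_0^{O(1)}P^{-2/5}N .
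\]

\emph{Step 2: dilation.}
Define
\[
(D_\ell Z)(\Delta,u,g)=\mathbf 1_{(\Delta,\ell)=1}\,Z(\Delta,\ell^{-1}u,g\mathrm a_\ell^{-1}).
\]
By Lemma \ref{le:dilation} the trace for $\ell$ now equals $\tr(Y^*V_\ell A_{\nu^\ell}D_\ell Z)$.

On every lattice, $D_\ell Z$ has Hilbert--Schmidt norm $O(N)$. Indeed, a given $L'$ arises from $O(\ell^k)$ lattices $L$. For each of them the bounded function $\widetilde F_1$ is non-zero at $O(N/\ell^k)$ points of $L'$, and $\sum|\widetilde F_2|^2\ll N$.

Using \eqref{eq:tail} as in Step 1, we may therefore restore $\nu$ in place of $\nu^\ell$ at a cost of $O(T_1^{O(1)}P^{-2/5}N)$. We may also omit the lattices with $\|(A_1)_L\|>T_2$, at a cost of $O(T_1^{O(1)}N/T_2)$. Let $A_1'$ denote $A_1$ with these lattices omitted, so that it has operator norm at most $T_2$. Since $\|Y\|_2\ll T_1^p$, it remains to prove
\begin{equation}\label{eq:goal}
\Bigl\|\sum_\ell\lambda(\ell)V_\ell A_1'D_\ell Z\Bigr\|_2\ll N/T_2 .
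\end{equation}

\emph{Step 3: freezing the archimedean variables.}
As $F_1$ is bounded, for any set $\mathcal D\subset\OO$ we have
\begin{equation}\label{eq:sparse}
\|Z\mathbf 1_{\Delta\in\mathcal D}\|_2^2\ll N\,\#\mathcal D .
\end{equation}
We may thus replace $Z$ by $Z'=f(\Delta)Z$, where $f$ is a smooth cut-off to the region in which $\|\Delta\|_v\geq N^{1/k}/T_3$ for all $v$. Explicitly,
\begin{equation}\label{eq:Zexplicit}
Z'(\Delta,u,g)=f(\Delta)\sum_{(y_1,y_2)\text{ of type }(\Delta,u)}\overline{F_1(y_1)}F_2(y_2)\,\omega^2\bigl((z_1,z_2)(y_1,y_2)^{-1}\bigr).
\end{equation}
The terms of this sum have disjoint supports in $g$. Multiplying $g$ on the right by a diagonal matrix $1+O(1/T_4)$ moves the argument of $\omega$ by $O(T_3/T_4)$.

Split $(P,2P]$ into $O(T_4)$ intervals of length $P/T_4$. On each, replace $\mathrm a_\ell$ and $V_\ell$ by their values at an endpoint. The total error in \eqref{eq:goal} is $O(T_2T_3N/T_4)$. Let $\lambda'$ be the restriction of $\lambda$ to one interval. It is enough to show that
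\begin{equation}\label{eq:goal2}
\Bigl\|\sum_{(\ell,\Delta)=1}\lambda'(\ell)Z'(\Delta,\ell^{-1}u,g)\Bigr\|_2\ll NT_5^{-1/2}.
\end{equation}

\emph{Step 4: characters.}
Expand $Z'$ in the characters $\chi(u)$ of $(\OO/\Delta)^\times$. The sum over $\ell$ multiplies the $\chi$-component by $\sum\lambda'(\ell)\overline\chi(\ell)$. Apply Lemma \ref{le:char} with $T=T_5$, and bound the excluded $\Delta$ by \eqref{eq:sparse}. This proves \eqref{eq:goal2} except for the components induced by the $O(T_6^2)$ primitive characters whose conductors have norm at most $T_6$.

Fix such a primitive character $\chi$, of conductor $\fq$, and let $Z_\chi$ be the corresponding component. For $\fq\mid\Delta$ it is $\chi(u)/\varphi(\Delta)$ times a sum as in \eqref{eq:Zexplicit}, taken over all types $(\Delta,u')$ and twisted by $\overline\chi(u')$. The condition $\fq\mid\Delta$ and the twist depend only on $y_1,y_2$ modulo $\fq$, so we split these variables into residue classes. We separate the variables in the smooth weight by Fourier series, at a cost of $T_3^{O(1)}$. The variable $g$ ranges over a set of volume $T_3^{O(1)}$, and $\varphi(\Delta)\gg NT_3^{-O(1)}$. By \eqref{eq:unfold},
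\[
\|Z_\chi\|_2^2\ll1+\frac{T_6^{O(1)}}N\max\sum_\Delta\Bigl|\sum_{\det(y_1,y_2)=\Delta}\overline{F_1'(y_1)}F_2'(y_2)\Bigr|^2 .
\]
In the maximum, $F_i'$ is the restriction of $F_i$ to a class modulo $\fq$, multiplied by some $e(\xi_i\cdot y_i)$ with $\|\xi_i\|\leq T_4N^{-1/2k}$. Each $F_2'$ is $T_9^{1/2}$-uniform. Lemma \ref{le:dense} with $T=T_8$ gives $\|Z_\chi\|_2\ll N/T_7$, and \eqref{eq:goal2} follows.
\end{proof}

\section{Main theorem}\label{sec:main}

It remains to treat functions of small complexity. For a primitive $w$ choose $w^*$ with $\det(w^*,w)=1$. The solutions of $\det(z,w)=b$ are $z=bw^*+jw$ with $j\in\OO$, and $z$ is primitive exactly when $(j,b)=1$.

\subsection{Poisson summation}
In the following lemma $M,N\gg1$ are arbitrary subject to $MN\asymp X$, and $E=(M/N)^{1/2}$.

\begin{lemma}\label{le:poisson}
Let $\phi(z)f(z,w)$ have complexity $Q\leq X$, where $f$ is smooth in both variables and supported on $z\in\B(CN)$ and $w$ of size $M$. Let $\mathbb E_j$ denote the mean value over $j\in\OO$, and put
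\[
\mathcal M(w)=\sum_b\nu(b)\,\mathbb E_j\phi(bw^*+jw)\int_{K_\infty}f(bw^*+sw,w)\,ds .
\]
Then
\[
\sum_{w\in\OO^2_*}\Bigl|\sum_{z\in\OO^2}\phi(z)f(z,w)\nu(\det(z,w))-\mathcal M(w)\Bigr|^2\ll X^{o(1)}Q^{O(1)}\frac{NE}B .
\]
The same holds if $z$ is restricted to be primitive and $\mathbf 1_{(j,b)=1}$ is inserted in the mean value.
\end{lemma}

\begin{proof}
Write $w^*=w'+\theta w$, with $w'$ orthogonal to $w$ at every place. Choose $w^*$ so that $\theta=\theta(w)$ lies in a fixed fundamental domain for $K_\infty/\OO$. If $\|\theta(w_1)-\theta(w_2)\|\leq M^{-1/k}$, then the element of $\Gamma$ which takes $(w_1^*,w_1)$ to $(w_2^*,w_2)$ is bounded. So a ball of radius $M^{-1/k}$ contains $\theta(w)$ for $O(1)$ vectors $w$ of size $M$.

In the primitive case we insert $\sum_{\fe\mid(j,b)}\mu(\fe)$ and fix $\fe$. In the other case we take $\fe=\OO$. Fix the classes of $w,w^*$ modulo the period $\fq$, and apply Poisson summation to $j\in\fe$ in classes modulo $\fe\fq$. The zero frequencies give $\mathcal M(w)$.

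Let $\xi\neq0$ be in the dual lattice of $\fe\fq$. It contributes $e(\Tr(\xi b\theta))$ times an amplitude $O(Q^{O(1)}/|\fe|E)$. The amplitude is negligible unless $\|\xi\|\leq X^{o(1)}QE^{1/k}$, which leaves $X^{o(1)}Q^{O(1)}|\fe|E$ frequencies. It depends smoothly on $w$, and we remove this dependence by Fourier series.

We obtain a trigonometric polynomial in $\theta$. Its frequencies $\xi b$ lie in the dual lattice of $\fq$ and have length at most $X^{o(1)}QM^{1/k}$. By the divisor bound each arises from $X^{o(1)}$ values of $b$. Let $q(\fe)$ be the least positive integer in $\fe$. By the large sieve, the sum of squares over $w$ is
\[
\ll X^{o(1)}Q^{O(1)}\frac M{|\fe|E}\sum_{q(\fe)\mid b}\nu(b)^2\ll X^{o(1)}Q^{O(1)}\frac{NE}{B\,q(\fe)^2}.
\]
The sum of $1/q(\fe)$ over the ideals $\fe$ that occur is $O(1)$. The triangle inequality completes the proof.
\end{proof}

\subsection{The main term}
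We have $L^2(\Omega)=\bigoplus_\fq\mathcal V_\fq$. Here $\mathcal V_\fq$ consists of the functions of period $\fq$ that are orthogonal to all functions whose period properly divides $\fq$. For a function $f$ on $\Omega\times K_\infty^2$, let $f_\fq$ be its components and let $\widehat f_\fq(\xi)\in\mathcal V_\fq$ be their Fourier transforms in the second variable. Extend $f$ by zero to non-primitive vectors and define the Radon transform
\[
\mathcal R_bf(w):=\int_{\widehat\OO\times K_\infty}f(bw^*+jw)\,dj,\qquad w\in\Omega\times K_\infty^2 .
\]

\begin{lemma}\label{le:radon}
Let $f$ be supported in $\Omega\times\B(CN)$, with $f_\fq=0$ for $|\fq|>X$. Then
\[
\int_{w\text{ of size }M}\Bigl|\sum_b\nu(b)\mathcal R_bf(w)\Bigr|^2dw\ll\sum_\fq\bigl(|\fq|^{-1/2}+X^{-\eta/2}\bigr)\int\frac{\|\widehat f_\fq(\xi)\|_{L^2(\Omega)}^2}{1+N^{1/2k}\|\xi\|}\,d\xi .
\]
\end{lemma}

\begin{proof}
The operator $\mathcal R_b$ is the tensor product of a finite and an archimedean part. After rescaling $z$ and $w$ to unit size, the archimedean part is a product of classical Radon transforms in real or complex planes. By the Fourier slice theorem each of these maps compactly supported $H^{-1/2}$ boundedly to $L^2$. This gives the weight in $\xi$.

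The finite part commutes with $\SL_2(\widehat\OO)$, so it preserves each $\mathcal V_\fq$. It has norm at most $1$ by Schur's test. Given $\fq$, the $b$ that are not prime to $\fq$ have total weight $O(X^{-\eta/2})$.

Let $(b,\fq)=1$ and $\phi\in\mathcal V_\fq$, extended by zero to $(\OO/\fq)^2$. Its Fourier transform is supported on primitive frequencies. Consider the mean of $\phi$ over the line $\det(z,w)=h$, as a function of $h\in\OO/\fq$. Its Fourier coefficients are those of $\phi$ at the frequencies orthogonal to $w$. A primitive frequency is orthogonal to a proportion at most $1/|\fq|$ of the primitive $w$. So the mean square over $w$ and $h$ is at most $\|\phi\|^2/|\fq|$. Rescaling $w$ shows that the mean square over $w$ is the same for all units $h$. Hence $\|\mathcal R_b\phi\|^2\leq\|\phi\|^2/\varphi(\fq)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\phi$ run over the union of orthonormal bases of the $\mathcal V_\fq$ with $|\fq|\leq T_9$. Let $\Theta\geq0$ be a smooth bump function on $K_\infty^2$ of integral $1$ and radius $N^{1/2k}/T_{10}$. Define
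\[
f_\phi(x)=\sum_zF(z)\overline{\phi(z)}\,\Theta(x-z),\qquad f=\sum_\phi\phi\otimes f_\phi .
\]
Let $F^\sharp(z)=\sum_\phi\phi(z)f_\phi(z)$ for primitive $z$, and let $F^\flat=F-F^\sharp$.

By \eqref{eq:equid}, the $\phi$ are orthonormal up to a negligible error with respect to the weights $\Theta(x-z)$ on primitive $z$. Hence $\sum_\phi|f_\phi(x)|^2\ll1$, and so $\int|f|^2\ll N$ and $\sum|F^\flat|^2\ll N$. For $\|\xi\|\leq T_9N^{-1/2k}$, formula \eqref{eq:equid} also gives
\[
\sum_zF^\flat(z)\overline{\phi(z)}e(-\xi\cdot z)=\bigl(1-\widehat\Theta(\xi)\bigr)\sum_zF(z)\overline{\phi(z)}e(-\xi\cdot z)+O\Bigl(\frac N{T_{10}}\Bigr)\ll\frac{T_9^{O(1)}N}{T_{10}} .
\]
Thus $F^\flat$ is $T_9$-uniform. Apply Proposition \ref{prop:minor} with $F_1=F$ and $F_2=F^\flat$. With Cauchy--Schwarz this gives
\[
\sum_wV'(w)|A_\nu F(w)|^2\ll\frac N{T_0}+\sum_wV'(w)|A_\nu F^\sharp(w)|^2 .
\]

We have $E/B\leq B^{-1/4}$. By Lemma \ref{le:poisson} we may replace $A_\nu F^\sharp$ by $\sum_b\nu(b)\mathcal R_bf$, and by \eqref{eq:equid} we may then replace the sum over $w$ by an integral. Both errors are $O(N/T_0)$.

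Now apply Lemma \ref{le:radon}, and put $R_1=R^{c_1}$ for a small $c_1=c_1(K)>0$. The terms with $|\fq|>R_1$ or $\|\xi\|>R_1N^{-1/2k}$ contribute $O(N(R_1^{-1/2}+X^{-\eta/2}))$. In the other terms the $R$-uniformity of $F$ gives $\widehat f_\phi(\xi)\ll R_1^{O(1)}N/R$. They contribute $O(R_1^{O(1)}NR^{-2})$. This proves the theorem. \qed

\section{Primes represented by the norm form}

Let $\nu$ be factorable, with each $\nu_j$ the uniform probability measure on the primes in $(P_j,2P_j]$. Fix a smooth bump function $V\geq0$ on $K_\infty$, supported near a large positive constant. Then all conjugates of $\alpha=a+b\sqrt d$ have size $\asymp B$ whenever $V(a/B)\nu(b)\neq0$. For ideals $\fn$ of $\OO$ prime to $2d$ put
\[
a_\fn:=\sum_{\substack{(a^2-db^2)=\fn\\ (a,b)=1}}V(a/B)\,\nu(b),
\]
and put $a_\fn=0$ for all other $\fn$. The total mass is $\asymp X^{1/2}$. The pairs with $(a,b)\neq1$ have mass $O(X^{1/2-\eta})$, so this condition may be dropped or restored in any sum with divisor-bounded weights.

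\subsection{Factorisations as determinants}
Let $\mathfrak O=\OO[\sqrt d]$. Call an ideal of $\mathfrak O$ \emph{primitive} if it is prime to $2d$ and not divisible by a prime of $\OO$. For $(\fd,2d)=1$, the number of primitive ideals of relative norm $\fd$ is
\[
\varrho(\fd)=\#\{x\in\OO/\fd:x^2\equiv d\bmod\fd\}.
\]
If $\alpha$ is counted by $a_\fn$, then $(\alpha)$ is primitive. Each factorisation $\fn=\fm\fm'$ comes from a unique factorisation $(\alpha)=\mathfrak M\mathfrak M'$ by taking relative norms.

Fix representatives $\fa$, prime to $2d$, for the finite group $\operatorname{Pic}(\mathfrak O)$. Writing $\mathfrak M=z\fa^{-1}$, we obtain $\alpha=zw$ with $z\in\fa$ and $w\in\fa^{-1}$. The coefficient of $\sqrt d$ in $zw$ defines a perfect $\OO$-bilinear pairing $\fa\times\fa^{-1}\to\OO$. As $\OO$ is principal, we can identify both modules with $\OO^2$ in such a way that
\[
b=\det(z,w).
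\]
Primitive ideals then correspond to primitive vectors. By Dirichlet's unit theorem we may take $z$ of size $|\fm|$ and $w$ of size $|\fm'|$.

\subsection{Type I sums}
Let $f$ be smooth, with derivatives $f^{(j)}\ll_j(\log X)^{O(j)}$. We claim that for $\gamma<\frac12+\frac1{2k}$ there is $\delta'>0$ with
\begin{equation}\label{eq:typeI}
\sum_{\substack{|\fd|\leq X^\gamma\\ (\fd,2d)=1}}\Bigl|\sum_{\fd\mid\fn}a_\fn f\Bigl(\frac{|\fn|}X\Bigr)-\frac{\varrho(\fd)}{|\fd|}\int f\Bigl(\frac tX\Bigr)\sigma(t)\,dt\Bigr|\ll X^{1/2-\delta'}.
\end{equation}
Here $\sigma(t)\,dt$ is the image of the measure $V(a/B)\,da\otimes\nu$ under $\mathcal N$, multiplied by the density of the $a$ for which $a^2-db^2$ is prime to $2d$. This density is positive and the same for all $b$ prime to $2d$.

To prove \eqref{eq:typeI}, drop the condition $(a,b)=1$. For each primitive ideal of relative norm $\fd$ with $|\fd|\asymp M$, fix one $w$ of size $M$ as above. The multiples $\alpha=zw$ are counted by a sum over all $z$, with a smooth weight and a congruence condition modulo $2d$. Apply Lemma \ref{le:poisson}. For given $b$, these multiples correspond to one residue class of $a$ modulo $\fd$. So the main term is $|\fd|^{-1}\int f(t/X)\sigma(t)\,dt$. By Cauchy--Schwarz the errors add up to $X^{1/2+o(1)}(E/B)^{1/2}$, where $E\asymp MX^{-1/2}$. This proves the claim.

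We compare $a_\fn$ with the sequence $c_\fn=c_0\sigma(|\fn|)$, defined on all ideals of $\OO$. The constant $c_0>0$ is given by
\[
c_0\operatorname{Res}_{s=1}\zeta_K(s)=\prod_\fp\Bigl(1-\frac{\varrho(\fp)\mathbf 1_{\fp\nmid2d}}{|\fp|}\Bigr)\Bigl(1-\frac1{|\fp|}\Bigr)^{-1}.
\]
The product converges because $\varrho(\fp)-1$ is a non-trivial quadratic character. With this choice the two sequences have the same density after sifting out small primes. Put $\mathcal X=\sum_\fp c_\fp\asymp X^{1/2}/\log X$.

\subsection{Type II sums}
The \emph{shape} of $\fn=\fp_1\cdots\fp_r$ is the decreasing tuple of the numbers $\log|\fp_i|/\log X$.

\begin{proposition}\label{prop:shapes}
Let $\eta_1>0$. Let $\mathcal P$ be a polytope of shapes, all of whose entries are at least $\eta_1$, on which some subsum lies within $\frac1{4k-4}-2\eps$ of $\frac12$. Then
\[
\sum_{\fn\text{ of shape in }\mathcal P}(a_\fn-c_\fn)=o(\mathcal X).
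\]
This remains true if all prime factors of $\fn$ are required to have degree one.
\end{proposition}

\begin{proof}
Both sequences are non-negative, and hyperplanes of shapes are negligible for $c_\fn$. By a smooth dyadic partition in each prime, it is enough to show for every $A$ that
\[
\sum_{\fm,\fm'}\beta(\fm)\beta'(\fm')(a_{\fm\fm'}-c_{\fm\fm'})\ll X^{1/2}(\log X)^{-A}.
\]
Here $\beta$ and $\beta'$ are convolutions of smooth dyadic weights on primes of norm $\gg X^{\eta_1/2}$. By symmetry we may assume that $\beta$ is supported on $|\fm|\asymp N$, with $N$ in the range of Theorem \ref{thm:main}.

Let $y=\exp(\sqrt{\log X})$. Let $\beta^\sharp(\fm)$ be the indicator that $\fm$ has no prime factor of norm at most $y$, multiplied by a smooth bounded function of $|\fm|$. We choose this function, using the prime ideal theorem, so that $\beta$ and $\beta^\sharp$ have the same density.

The sum with $\beta^\sharp$ in place of $\beta$ is acceptable. Indeed, the fundamental lemma \cite[Chapter 6]{Opera} and \eqref{eq:typeI} evaluate its first part, since $\frac1{4k-4}<\frac1{2k}$. The factor $\varrho(\fm')$ in the main term averages to $1$ by the Siegel--Walfisz theorem, and our choice of $c_0$ matches the second part. The sum of $(\beta-\beta^\sharp)(\fm)\beta'(\fm')c_{\fm\fm'}$ is acceptable by the choice of $\beta^\sharp$.

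It remains to bound the sum of $(\beta-\beta^\sharp)(\fm)\beta'(\fm')a_{\fm\fm'}$. Choose a smooth function $f_0$ on $(K(\sqrt d)\otimes\R)^\times$ which is invariant under positive scalars, has compact support modulo them, and satisfies $\sum_{\epsilon\in\mathfrak O^\times}f_0(\epsilon z)=1$. For each $\fa$, if $z\fa^{-1}$ is a primitive ideal of relative norm $\fm$, put
\[
F(z)=f_0(z)(\beta-\beta^\sharp)(\fm),
\]
and put $F(z)=0$ otherwise.

We check that $F$ is $(\log X)^A$-uniform for every $A$. The sums in the definition of uniformity expand into sums of $\beta-\beta^\sharp$ against Hecke characters of $K(\sqrt d)$, with conductors and frequencies bounded by a power of $\log X$. Non-primitive ideals without small prime factors have density $O(1/y)$ and may be included. For a character that is not a power of the norm, the sum for $\beta$ is negligible by the Siegel--Walfisz theorem. The sum for $\beta^\sharp$ is negligible by the fundamental lemma and Poisson summation. For a power of the norm the two main terms cancel by the choice of $\beta^\sharp$, because $\varrho(\fp)$ averages to $1$ over the primes of norm greater than $y$.

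Finally we separate $z$ and $w$ in $V(a/B)$ by Fourier series. The remaining sum becomes a combination of sums of $F(z)e(\xi\cdot z)\nu(\det(z,w))$ against bounded functions of primitive $w$. By Cauchy--Schwarz and Theorem \ref{thm:main} it is $O(X^{1/2}(\log X)^{-A})$ for every $A$.
\end{proof}

\subsection{The sieve}

\begin{proposition}\label{prop:sieve}
If $k\leq5$, $\eps$ is small and $X$ is large, then $\sum_\fp a_\fp\geq\mathcal X/20$.
\end{proposition}

\begin{proof}
Define the \emph{length} of an ideal $\fd$ as $16\log|\fd|/\log X$. Proposition \ref{prop:shapes} applies when there is a divisor with length in $I=[7+32\eps,9-32\eps]$. Call $\fn$ \emph{rough} if all its prime factors have length at least $2-64\eps$, which is the length of the interval $I$. Call it \emph{critical} if it is rough and has no divisor with length in $I$. From now on we suppress terms $O(\eps)$ in lengths.

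Let $n_2(\fn)$ count the unordered pairs of prime factors of $\fn$ with lengths in $[3,7/2]$. Let $n_3(\fn)$ count the unordered triples with lengths in $[2,5/2]$. Put
\[
m(\fn)=\sum_{\fd\mid\fn,\ |\fd|<X^{1/2}}\mu(\fd),\qquad\Lambda^-(\fn)=m(\fn)-6n_2(\fn)-4n_3(\fn).
\]

\emph{Step 1.} We show that
\begin{equation}\label{eq:transfer}
\sum_{\fn\text{ critical}}(a_\fn-c_\fn)\Lambda^-(\fn)=o(\mathcal X).
\end{equation}
By Proposition \ref{prop:shapes} we may extend the sum to all rough $\fn$. It then becomes a sum, over $\fd$ of length at most $8$, of sums over the rough multiples of $\fd$. If the length of $\fd$ is in $I$, the proposition applies.

Otherwise, take $\eta_1$ small and iterate Buchstab's identity between $X^{\eta_1}$ and the roughness bound. Stop when the product $\fe$ of the extracted primes first brings the length of $\fd\fe$ into $I$. No step can jump over $I$. The stopped terms are covered by Proposition \ref{prop:shapes}. The other terms count the multiples of $\fd\fe$ free of primes of norm below $X^{\eta_1}$, where $|\fd\fe|<X^{1/2}$. By \eqref{eq:typeI} and the fundamental lemma of level $X^{1/20}$, they contribute $O(\eta_1^{-O(1)}e^{-1/(20\eta_1)}\mathcal X)+o(\mathcal X)$. Letting $\eta_1\to0$ proves \eqref{eq:transfer}.

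The critical $\fn$ that are not square-free are negligible. Indeed, they are divisible by some $\fp^2$ with $\fp$ of length in $[2,7]$, and for given $b$ there are $O(1+X^{1/2}|\fp|^{-2})$ such $a$.

\emph{Step 2.} Let $\fn$ be critical and square-free, with $r\geq2$ prime factors of lengths $x_1\geq\dots\geq x_r\geq2$. We show that
\begin{equation}\label{eq:mbounds}
-2\cdot\mathbf 1_{r=3}-2n_3(\fn)\leq m(\fn)\leq6n_2(\fn)+4n_3(\fn).
\end{equation}
Each subset of the $x_i$ is either \emph{small}, with sum below $7$, or \emph{large}, with sum above $9$. Complementation exchanges the two kinds, and $m(\fn)$ is the sum of $(-1)^{\#S}$ over the small subsets $S$. It vanishes if $r$ is even or if $\{x_1\}$ is large. We may therefore assume that $r\in\{3,5,7\}$ and that all singletons are small.

If $r=3$, then $m(\fn)=-2$.

If $r=7$, then any four parts form a large set, so $m(\fn)=1-7+21-35=-20$. Since $x_1+x_2+x_3<7$ we have $x_2<5/2$, and so $n_3(\fn)\geq20$.

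Let $r=5$, and let $s$ be the number of large pairs. Then $m(\fn)=1-5+(10-s)-s=6-2s$. Any two large pairs intersect, so $s\leq4$.
\begin{itemize}
\item If $s=0$, then $x_1+x_2<7$ and $x_3+x_4+x_5>9$. So $x_2,x_3\in[3,7/2]$ and $n_2\geq1$.
\item If $s=1$, then $x_1+x_3<7$ and $x_3+x_4+x_5<7$. The first inequality gives $16<14-x_3+x_4+x_5$. With the second it gives $x_3<5/2$, so $n_3\geq1$.
\item If $s=2$, then $x_1+x_3>9$, $x_1+x_4<7$ and $x_2+x_3<7$. The first two force $x_3>4$, which contradicts the third.
\item If $s=3$, then $m(\fn)=0$.
\item If $s=4$, then $\{x_1,x_5\}$ is large. So $x_2+x_3+x_4<7$, which gives $x_3<5/2$ and $n_3\geq1$.
\end{itemize}
This proves \eqref{eq:mbounds}.

\emph{Step 3.} Primes are critical and have $\Lambda^-=1$. The upper bound in \eqref{eq:mbounds} gives $\sum_\fp a_\fp\geq\sum_{\text{critical}}a_\fn\Lambda^-(\fn)+o(\mathcal X)$. By \eqref{eq:transfer} and the lower bound in \eqref{eq:mbounds},
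\[
\sum_\fp a_\fp\geq\mathcal X-2\sum_{\substack{\fn\text{ critical}\\ r=3,\ x_1<7}}c_\fn-6\sum_{\fn\text{ rough}}c_\fn\bigl(n_2(\fn)+n_3(\fn)\bigr)+o(\mathcal X).
\]
Here we used that $m(\fn)=0$ when $\{x_1\}$ is large. We evaluate the two losses by the prime ideal theorem, up to $O(\eps\mathcal X)$.

For $x+y+z=1$ we have $1/(xyz)=1/(xy)+1/(yz)+1/(zx)$. So the first loss is $\mathcal X$ times
\[
\int_2^7\log\Bigl(\frac7{9-x}\Bigr)\frac{dx}x\leq\sum_{j=3}^7\frac1j\log\frac7{9-j}<0.568,
\]
since the integrand is increasing. The Buchstab function is less than $0.568$ on $[2,\infty)$. So the second loss is at most $\mathcal X$ times
\[
6\cdot8\cdot0.568\,\Bigl(\frac12\log^2\frac76+\frac16\log^3\frac54\Bigr)<0.376 .
\]
As $1-0.568-0.376>1/20$, the proposition follows.
\end{proof}

\subsection{Proof of Theorems \ref{thm:primes} and \ref{thm:parity}}
There are $O(X^{1/2})$ prime ideals of norm $O(X)$ and degree greater than one, and $a_\fn\leq X^{o(1)}/B$. So for $k\leq5$, Proposition \ref{prop:sieve} shows that the pairs $(a,b)$ with $\mathcal N(a,b)$ prime have mass $\gg B^k/\log B$. For any $k\geq3$ and $r\geq2$, Proposition \ref{prop:shapes} gives the same bound for products of $r$ distinct primes. For this we take a small open polytope of shapes with $r$ distinct entries and a subsum close to $1/2$.

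The weight $\nu$ is uniform on $\gg B/(\log B)^J$ integers. Hence each choice of $P_1,\dots,P_J$ produces $\gg B^{k+1}/(\log B)^{J+1}$ pairs.

Let $B$ be a power of $2$ that is a sufficiently small constant multiple of $H$. Fix $J$ and disjoint subintervals $I_1,\dots,I_{J-1}$ of $[\eta,2\eta]$ such that $\frac1{2k}-I_1-\dots-I_{J-1}\subset[\eta',2\eta']$. For $j<J$ let $P_j$ run over the powers of $2$ with $\log P_j/\log X\in I_j$, and let $P_J$ be determined by $B$. There are $\gg(\log B)^{J-1}$ choices. They give disjoint sets of $b$, and all our estimates are uniform in them. Summing over the choices gives $\gg H^{k+1}/(\log H)^2$ pairs. Each value of $\mathcal N$ arises from $H^{o(1)}$ of these pairs, so infinitely many distinct values occur. \qed

\end{document}
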